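\documentclass[leqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{{\rm Id}}
\newcommand{\Op}{{\rm Op}}
\newcommand{\dist}{{\rm dist}}

\begin{document}
\title[]{Geometric control of waves by Sobolev dampings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Burq and G\'erard conjectured that their generalized geometric control condition implies the uniform stabilization of waves for every bounded measurable damping. We prove this on every closed Riemannian manifold of dimension $d\geq 2$ for the bounded dampings which belong to $W^{s,p}$ with $sp\geq d-1$. The proof also applies to systems, under the necessary assumption that no eigenfunction is undamped. We then show that the threshold is exact for systems. On every such manifold there is a $2\times 2$ damping which belongs to all the spaces $W^{s,p}$ with $sp<d-1$, satisfies both conditions, and does not stabilize uniformly. The scalar conjecture below the threshold is not settled here.
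\end{abstract}
\maketitle

\section{Introduction}

The energy of a damped wave on a closed manifold decays at a uniform exponential rate when every long enough geodesic meets the region where the damping acts. For continuous dampings, this is the geometric control theorem of Rauch and Taylor~\cite{RT}, which was extended to boundary problems in~\cite{BLR}. Klein~\cite{Klein} obtained the corresponding result for systems with a smooth matrix damping. We study how much regularity such a statement requires.

\medskip

A measurable damping has no meaningful restriction to a single geodesic. Burq and G\'erard~\cite{BG} therefore replaced geodesics by thin tubes. They showed that the resulting generalized geometric control condition is necessary for uniform stabilization, and they conjectured that it is sufficient for every bounded damping. They proved this on two-dimensional tori for dampings built from polygons. Rouveyrol~\cite{Rou} considered polyhedra in tori of higher dimension, and Zhu~\cite{Zhu} treated examples on spheres and Zoll surfaces. These works use the shape of the damped region. Sobolev dampings on $\mathbb T^2$ are studied by Jaye and Sethi~\cite{JS}, who construct a damping in $H^{1/2}$ which controls the geodesics while vanishing on a dense open set.

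\medskip

We prove two results, both valid on an arbitrary closed manifold of dimension $d\geq2$. The first one, Theorem~\ref{thm:positive}, establishes the conjecture for all bounded dampings in $W^{s,p}$ with $sp\geq d-1$, the endpoint included. On a surface this covers $H^{1/2}$ and $W^{1,1}$. It holds for systems as well, provided that no eigenfunction is annihilated by the damping. The second one, Theorem~\ref{thm:negative}, shows that the statement for systems is false whenever $sp<d-1$. In particular, the matrix version of the conjecture is false on every such manifold, and the Sobolev spaces in which it holds are completely determined. Our examples need two components, and we neither prove nor disprove the scalar conjecture when $sp<d-1$.

\medskip

Both results come from the scale $\lambda^{-1/2}$, the width of a Gaussian beam of frequency $\lambda$. Above this scale, the positions of a wave at different times almost commute, and averages along geodesics control the damping. The condition $sp\geq d-1$ makes the part of the damping below this scale negligible. We show this with Sogge's estimates~\cite{Sogge}, much as $L^4$ estimates are used for rough coefficients on tori in~\cite{BBZ}. At the scale $\lambda^{-1/2}$ itself, the Jacobi fields act on beams through the Schr\"odinger representation of the Heisenberg group. The phases produced by this action allow us to build a beam whose polarization turns along every nearby geodesic. A damping which vanishes on that polarization is seen by all the geodesics, but hardly by the beam.

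\medskip

Section~\ref{sec:waves} contains the definitions and some elementary facts. In Section~\ref{sec:packets}, we prove a lower bound for dampings which vary slightly above the critical scale, and we deduce the stabilization theorem in Section~\ref{sec:stab}. The examples are constructed in Section~\ref{sec:examples}. Two functional analytic proofs are postponed to the appendices.

\section{Damped waves and geometric control}\label{sec:waves}

Let $(M,g)$ be a smooth connected compact Riemannian manifold without boundary, of dimension $d\geq2$. For $\rho\in S^*M$, we denote by $\gamma_\rho$ the unit speed geodesic issued from $\rho$. The volume of $S\subset M$ is $|S|$. The spaces $W^{s,p}$, with $s>0$ and $1\leq p<\infty$, are the Sobolev--Slobodeckij spaces.

\subsection{Uniform stabilization}

A \emph{damping} of size $m\geq1$ is a bounded measurable function $a$ on $M$ with values in the non-negative Hermitian $m\times m$ matrices. For $\C^m$-valued functions, we consider the equation and the energy
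\begin{equation}\label{eq:wave}
\partial_t^2u-\Delta u+a\,\partial_tu=0,\qquad
E(u,t)=\frac12\int_M\left(|\nabla u|^2+|\partial_tu|^2\right)dx.
\end{equation}
This equation defines a contraction semigroup $S(t)$ on the energy space $\mathcal H=(H^1/\C^m)\times L^2$. We say that $a$ \emph{stabilizes uniformly} if $\|S(t)\|\leq Ce^{-\omega t}$ for some $C,\omega>0$. An obvious necessary condition is
\begin{equation}\tag{UC}
a\varphi\neq0\ \mbox{ for every eigenfunction $\varphi:M\to\C^m$ of $\Delta$, constants included.}
\end{equation}
By strong unique continuation~\cite{Aro}, the zero set of an eigenfunction has measure zero. Hence (UC) holds as soon as $a$ is invertible on a set of positive measure, and in particular for every non-zero scalar damping.

\medskip

Let $\mathcal E_{\lambda,\eps}\subset L^2(M;\C^m)$ be the range of ${\bf 1}_{[\lambda,\lambda+\eps]}(\sqrt{-\Delta})$. The next criterion is classical, see~\cite{RTTT}. We include its proof in Appendix~A.

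\begin{proposition}\label{prop:window}
Assume that there exist $\eps,\delta>0$ such that
\begin{equation}\label{eq:window}
(av,v)_{L^2}\geq\delta\|v\|_{L^2}^2\qquad\mbox{for all }\lambda\geq0\mbox{ and }v\in\mathcal E_{\lambda,\eps}.
\end{equation}
Then $a$ stabilizes uniformly.
\end{proposition}

\subsection{Tubes and geodesics}

We set
$$\Gamma_{\rho,\ell,T}=\{x\in M:\ \dist(x,\gamma_\rho([0,T]))<\ell\}.$$
For fixed $T$ and small $\ell$, the volume of this tube is comparable to $\ell^{d-1}$, uniformly in~$\rho$.

\begin{definition}
The damping $a$ satisfies the generalized geometric control condition {\rm (GGCC)} if there exist $T,c,\ell_0>0$ such that
$$
\frac1{|\Gamma_{\rho,\ell,T}|}\int_{\Gamma_{\rho,\ell,T}}a(x)\,dx\geq c\,\Id
\qquad\mbox{for all }\rho\in S^*M\mbox{ and }0<\ell\leq\ell_0 .
$$
\end{definition}

For $m=1$, this is the condition of~\cite{BG}. We need to pass from tubes to geodesics and back. Fix a smooth function $\chi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$, and set
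\begin{equation}\label{eq:moll}
a_\ell(x)=\frac{\int_M\chi(\dist(x,y)/\ell)\,a(y)\,dy}{\int_M\chi(\dist(x,y)/\ell)\,dy}.
\end{equation}
Then $0\leq a_\ell\leq\|a\|_\infty\Id$, and $a_\ell$ has Lipschitz constant at most $C\|a\|_\infty/\ell$.

\begin{lemma}\label{lem:tubes}
\begin{enumerate}
\item If $a$ satisfies {\rm (GGCC)} in time $T$, there exists $c_1>0$ such that $\int_0^Ta_\ell(\gamma_\rho(t))\,dt\geq c_1\Id$ for all $\rho$ and all small $\ell$.
\item Let $T$ be smaller than the injectivity radius. If $a$ is continuous and $\int_0^Ta(\gamma_\rho(t))\,dt\geq c_1\Id$ for all $\rho$, with $c_1>0$, then $a$ satisfies {\rm (GGCC)} with constants which depend only on $(M,g)$, $T$ and $c_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $y\in\Gamma_{\rho,\ell/4,T}$, the set of $t\in[0,T]$ such that $\dist(\gamma_\rho(t),y)\leq\ell/2$ has measure at least $\ell/4$. Therefore
$$\int_0^Ta_\ell(\gamma_\rho(t))\,dt\geq C^{-1}\ell^{1-d}\int_{\Gamma_{\rho,\ell/4,T}}a(y)\,dy,$$
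which gives (1).

For (2), we integrate the hypothesis over the ball of $S^*M$ with centre $\rho$ and radius $\ell/C$. If $C$ is large, the image of this ball by the geodesic flow at time $t\leq T$ projects into $B(\gamma_\rho(t),\ell)$, with fibres of measure $O(\ell^{d-1})$. The flow preserves the Liouville measure, so
$$
c_1\ell^{2d-1}\Id\leq C'\ell^{d-1}\int_0^T\!\!\int_{B(\gamma_\rho(t),\ell)}a(x)\,dx\,dt
\leq 2C'\ell^{d}\int_{\Gamma_{\rho,\ell,T}}a(x)\,dx .
$$
The last inequality holds because a minimizing geodesic spends a time at most $2\ell$ in a ball of radius $\ell$.
\end{proof}

\section{Wave packets and Lipschitz dampings}\label{sec:packets}

We use the semi-classical calculus, the functional calculus and Egorov's theorem in bounded time, as presented in~\cite{Zw}. They are applied only to smooth symbols which do not depend on the semi-classical parameter $h$.

\subsection{The wave packet transform}

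On $\R^d$, the formula
$$
\mathcal B_hv(x,\xi)=(2\pi h)^{-d/2}(\pi h)^{-d/4}\int_{\R^d}e^{\frac ih\xi\cdot(x-y)-\frac{|x-y|^2}{2h}}v(y)\,dy
$$
defines an isometry from $L^2(\R^d)$ into $L^2(\R^{2d})$. If $q$ is bounded with all its derivatives and $Q=\Op_h(q)$, then $\mathcal B_h^*q\mathcal B_h=Q+O(h)$ in operator norm, see~\cite{Folland,Zw}. Consequently,
$$
(\mathcal B_hQ-q\mathcal B_h)^*(\mathcal B_hQ-q\mathcal B_h)
=Q^*Q-Q^*\mathcal B_h^*q\mathcal B_h-\mathcal B_h^*\bar q\mathcal B_hQ+\mathcal B_h^*|q|^2\mathcal B_h=O(h).
$$

We fix a finite family of real smooth functions $\psi_i$ on $M$, each supported in a chart, with $\sum_i\psi_i^2=1$. Let $W_iv$ be the transform by $\mathcal B_h$ of $(\det g)^{1/4}\psi_iv$, written in the $i$-th chart. Then $W=(W_i)_i$ is an isometry from $L^2(M)$ into $\bigoplus_iL^2(\R^{2d})$.

Let $q\in C^\infty(T^*M)$ be independent of $\xi$ for large $|\xi|$. Let $\tilde\psi$ be any cut-off supported in the $i$-th chart and equal to $1$ near ${\rm supp}\,\psi_i$. Since $\psi_i\Op_h(q)=\Op_h(\tilde\psi q)\psi_i+O(h)$, the preceding computation gives
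\begin{equation}\label{eq:intertwine}
W_i\,\Op_h(q)=\tilde\psi q\,W_i+O(h^{1/2}).
\end{equation}

\subsection{Lipschitz functions of the position}

The following lemma carries \eqref{eq:intertwine} over to functions of low regularity. Its proof, given in Appendix~B, is the usual approximation of an almost commuting operator by one of finite propagation.

\begin{lemma}\label{lem:lip}
Let $A=(A_1,\dots,A_N)$ and $B=(B_1,\dots,B_N)$ be two commuting families of bounded self-adjoint operators, acting on Hilbert spaces $H$ and $H'$. Let $W:H\to H'$ satisfy $\|W\|\leq1$ and $\|WA_j-B_jW\|\leq\eta$ for all $j$. If $f:\R^N\to\C$ is bounded by $1$ and $\Lambda$-Lipschitz, then
$$\|Wf(A)-f(B)W\|\leq C_N\sqrt{\eta\Lambda}.$$
\end{lemma}

\begin{proposition}\label{prop:lip}
Let $T,c_1,C_0>0$. There exist $R,\eps,\lambda_0>0$ with the following property. Let $\lambda\geq\lambda_0$, and let $b$ be a damping of size $m$ such that
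$$
\|b\|_\infty\leq C_0,\qquad {\rm Lip}(b)\leq C_0\frac{\sqrt\lambda}R,\qquad
\int_0^Tb(\gamma_\rho(t))\,dt\geq c_1\Id\quad\mbox{for all }\rho .
$$
Then $(bv,v)_{L^2}\geq\frac{c_1}{2T}\|v\|^2_{L^2}$ for all $v\in\mathcal E_{\lambda,\eps}$.
\end{proposition}

\begin{proof}
Set $h=1/\lambda$. We may assume $R\geq1$, $\eps\leq1$, $\lambda\geq R^2$ and $\|v\|_{L^2}=1$. The constants below do not depend on $R,\eps,\lambda,b,v$. We embed $M$ in $\R^N$, with coordinate functions $x_1,\dots,x_N$. Using a tubular neighbourhood and a cut-off, we extend $b$ to a non-negative matrix function on $\R^N$, bounded by $C_0$ and with Lipschitz constant at most $C\sqrt\lambda/R$.

Choose a real function $\theta\in C_c^\infty((0,\infty))$ such that $\theta(r)=\sqrt r$ on $[1/2,2]$. Set
$$U(t)=\exp\left(-\tfrac{it}h\,\theta(-h^2\Delta)\right),$$
and let $\Phi^t$ be the Hamiltonian flow of $\theta(|\xi|_g^2)$. For each $t$, the operators $A_j(t)=U(t)^*x_jU(t)$ commute, and
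$$b(A(t))=U(t)^*\,b\,U(t).$$
Egorov's theorem gives $A_j(t)=\Op_h(x_j\circ\Phi^t)+O(h)$, uniformly for $t\in[0,T]$.

Fix real cut-offs $\tilde\psi_i$ as in \eqref{eq:intertwine}. Let $B_j(t)$ be the multiplication by $\tilde\psi_i\cdot(x_j\circ\Phi^t)$ on the $i$-th copy of $L^2(\R^{2d})$. Then $WA_j(t)-B_j(t)W=O(h^{1/2})$. Applying Lemma~\ref{lem:lip} to the entries of $b$, we obtain
\begin{equation}\label{eq:average}
\int_0^T(b\,U(t)v,U(t)v)\,dt=\left(\int_0^Tb(B(t))\,dt\;Wv,\,Wv\right)+O(R^{-1/2}).
\end{equation}

The operator $\int_0^Tb(B(t))\,dt$ is the multiplication by a non-negative matrix function. In the $i$-th copy, this function is at least $c_1\Id$ on
$$\Omega_i=\{(x,\xi):\ \tilde\psi_i(x)=1,\ 1/2<|\xi|_g^2<2\},$$
because the trajectories of $\Phi^t$ issued from this set project onto unit speed geodesics.

Take $f\in C_c^\infty((1/2,2))$ equal to $1$ near $1$. For large $\lambda$ we have $v=f(-h^2\Delta)v$. We apply \eqref{eq:intertwine} to $q=f(|\xi|_g^2)$, with a cut-off supported in $\{\tilde\psi_i=1\}$. This shows that the norm of $W_iv$ outside $\Omega_i$ is $O(h^{1/2})$. Hence the right-hand side of \eqref{eq:average} is at least $c_1-Ch-CR^{-1/2}$.

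Finally, $\|U(t)v-e^{-it\lambda}v\|_{L^2}\leq\eps t$. We conclude that
$$T\,(bv,v)\geq c_1-Ch-CR^{-1/2}-C\eps,$$
and it remains to choose $R$ large, $\eps$ small and $\lambda_0$ large.
\end{proof}

\section{Stabilization by Sobolev dampings}\label{sec:stab}

\begin{theorem}\label{thm:positive}
Let $m\geq1$, and let $a$ be a damping of size $m$ which belongs to $W^{s,p}$ with $sp\geq d-1$. If $a$ satisfies {\rm (GGCC)} and {\rm (UC)}, then it stabilizes uniformly.
\end{theorem}

\begin{remark}
When $m=1$, condition {\rm (UC)} follows from {\rm (GGCC)}, and the latter is necessary by~\cite{BG}. Thus a scalar damping in $W^{s,p}$, $sp\geq d-1$, stabilizes uniformly if and only if it satisfies {\rm (GGCC)}.
\end{remark}

The regularity of $a$ is used only through the next lemma.

\begin{lemma}\label{lem:approx}
Let $a\in W^{s,p}\cap L^\infty$ with $sp\geq d-1$. Set $q=\max(p,d)$ and $\sigma=(d-1)/q$. Then $\|a-a_\ell\|_{L^q}=o(\ell^\sigma)$ as $\ell\to0$.
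\end{lemma}

\begin{proof}
Let $f$ be an entry of $a$, multiplied by a cut-off and written in a chart, and let $f=\sum_{j\geq0}f_j$ be its Littlewood--Paley decomposition. We have $\|f_j\|_{L^p}\leq C2^{-js}\|f\|_{W^{s,p}}$. Since smooth functions are dense in $W^{s,p}$, it follows that $\|f_j\|_{L^p}=o(2^{-js})$. The $f_j$ are also uniformly bounded, so
$$\|f_j\|_{L^q}\leq\|f_j\|_{L^p}^{p/q}\|f_j\|_{L^\infty}^{1-p/q}=o(2^{-j\sigma}).$$
As $0<\sigma<1$, we deduce
$$\|f(\cdot+y)-f\|_{L^q}\leq C\sum_{j}\min(1,2^j|y|)\,\|f_j\|_{L^q}=o(|y|^\sigma).$$
In a chart, \eqref{eq:moll} gives $|a-a_\ell|(x)\leq C\ell^{-d}\int_{|y|\leq C\ell}|a(x+y)-a(x)|\,dy$. We conclude by Minkowski's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:positive}]
Sogge's theorem~\cite{Sogge} states that, for $\lambda\geq1$ and $v\in\mathcal E_{\lambda,1}$,
$$
\|v\|_{L^r}\leq C\lambda^{\frac{d-1}2\left(\frac12-\frac1r\right)}\|v\|_{L^2},\qquad 2\leq r\leq\frac{2(d+1)}{d-1}.
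$$
Since $q\geq(d+1)/2$, we may take $r=2q/(q-1)$, which gives $\|v\|_{L^r}^2\leq C\lambda^{\sigma/2}\|v\|^2_{L^2}$.

Let $T$ and $c_1$ be as in Lemma~\ref{lem:tubes}(1). Choose $C_0$ such that $\|a_\ell\|_\infty\leq C_0$ and ${\rm Lip}(a_\ell)\leq C_0/\ell$. Let $R$ and $\eps\leq 1$ be given by Proposition~\ref{prop:lip}, and set $\ell=R\lambda^{-1/2}$. For large $\lambda$ and $v\in\mathcal E_{\lambda,\eps}$, that proposition gives
$$(a_\ell v,v)\geq\frac{c_1}{2T}\|v\|^2_{L^2}.$$
On the other hand, by H\"older's inequality and Lemma~\ref{lem:approx},
$$
|((a-a_\ell)v,v)|\leq C\|a-a_\ell\|_{L^q}\,\lambda^{\sigma/2}\|v\|^2_{L^2}=o(1)\,R^\sigma\|v\|^2_{L^2}\qquad(\lambda\to\infty).
$$
As $R$ is fixed, \eqref{eq:window} holds for all $\lambda$ larger than some $\lambda_1$.

We now decrease $\eps$ so that each interval $[\lambda,\lambda+\eps]$ with $\lambda\leq\lambda_1$ contains at most one point of the spectrum of $\sqrt{-\Delta}$. Only finitely many eigenspaces are involved, and on each of them the form $(av,v)$ is positive definite by (UC). Hence \eqref{eq:window} holds for all $\lambda\geq 0$, and Proposition~\ref{prop:window} applies.
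\end{proof}

\section{Examples}\label{sec:examples}

We now show that, for systems, the condition $sp\geq d-1$ cannot be weakened on any manifold.

\begin{theorem}\label{thm:negative}
Let $m\geq2$, and let $T\in(0,1]$ be smaller than the injectivity radius of $M$. There exists a damping $a$ of size $m$, with $0\leq a\leq\Id$, such that:
\begin{enumerate}
\item $a\in W^{s,p}$ for all $s,p$ with $sp<d-1$;
\item $a$ satisfies {\rm (GGCC)} in time $T$, and it satisfies {\rm (UC)};
\item $\|S(t)\|=1$ for all $t\geq0$.
\end{enumerate}
\end{theorem}

It suffices to treat $m=2$, since one can then add an identity block. We first describe the beams and the matrices which enter the construction.

\subsection{Gaussian beams}\label{subsec:beams}

We recall the classical construction of beams, see~\cite{Ralston}. Let $\gamma$ be a unit speed geodesic. Its Fermi coordinates are $(\tau,y)\mapsto\exp_{\gamma(\tau)}y$, where $y\in\dot\gamma(\tau)^\perp$ and this space is identified with $\R^{d-1}$ by parallel transport. We write the Jacobi equation as $J''+K(\tau)J=0$, with $K$ symmetric. In these coordinates,
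$$
g^{\tau\tau}=1+Ky\cdot y+O(|y|^3),\qquad g^{\tau j}=O(|y|^2),\qquad g^{jk}=\delta_{jk}+O(|y|^2),
$$
and the first order coefficients of $\Delta$ are $O(|y|)$.

Let $w(\tau,z)$ be smooth in $\tau$ and Schwartz in $z\in\R^{d-1}$, and assume that
\begin{equation}\label{eq:schro}
2i\partial_\tau w+\Delta_zw-(Kz\cdot z)\,w=0.
\end{equation}
The norm $\|w(\tau)\|_{L^2}$ is then constant, and we normalize it to $1$. We set
\begin{equation}\label{eq:beam}
u_\lambda(t,\tau,y)=\lambda^{\frac{d-1}4-1}\,e^{i\lambda(\tau-t)}\,\alpha(\tau-t)\,\alpha_1(y)\,w(\tau,\sqrt\lambda\,y).
\end{equation}
Here $\alpha\in C_c^\infty((-1,1))$ has $L^2$ norm $1$, and $\alpha_1$ is a cut-off equal to $1$ near $0$. Both have small supports, so that for each $t$ the function $u_\lambda(t)$ lives in a single Fermi chart. It is thus a smooth function on $M$, even if $\gamma$ meets itself.

In $(\partial_t^2-\Delta)u_\lambda$, the terms of leading order cancel by \eqref{eq:schro}. The expansion of the metric shows that, uniformly for bounded $t$,
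\begin{equation}\label{eq:residual}
\|(\partial_t^2-\Delta)u_\lambda\|_{L^2}=O(\lambda^{-1/2}),\qquad
\|\partial_tu_\lambda+i\lambda u_\lambda\|_{L^2}=O(\lambda^{-1}),\qquad E(u_\lambda,t)\to1.
\end{equation}

We shall follow beams for a long time, along the geodesics given by the next lemma.

\begin{lemma}\label{lem:geod}
For every $L>0$, there is a geodesic $\gamma$ satisfying one of the following:
\begin{enumerate}
\item[(i)] the map $\tau\mapsto(\gamma(\tau),\dot\gamma(\tau))$ is injective on $[-2,L+2]$;
\item[(ii)] $\gamma$ has minimal period $\tau_0\leq L+4$, and all its normal Jacobi fields are $\tau_0$-periodic vector fields.
\end{enumerate}
In both cases, $\gamma$ has finitely many self-intersections on $[-2,L+2]$, the parameters being counted modulo $\tau_0$ in case {\rm (ii)}.
\end{lemma}

\begin{proof}
If no geodesic satisfies (i), every $\rho\in S^*M$ has a minimal period $\tau(\rho)\leq L+4$. These periods are bounded below. Choose $\rho$ with $2\tau(\rho)>\sup\tau$. If $\rho_j\to\rho$, any limit of $\tau(\rho_j)$ is a positive multiple of $\tau(\rho)$, so it is equal to $\tau(\rho)$. The Poincar\'e map of this orbit is therefore the identity near $\rho$. So is its differential, which gives (ii).

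A geodesic cannot pass through a point with two opposite velocities, since its velocity would then vanish halfway between the two passages. Hence the self-intersections are not tangential, and they are isolated.
\end{proof}

\subsection{A rotating polarization}\label{subsec:pol}

Let $Y_1,Y_2$ be the matrix solutions of the Jacobi equation with $Y_1(0)=Y_2'(0)=\Id$ and $Y_1'(0)=Y_2(0)=0$. For $\kappa>0$, set $Y=Y_1+i\kappa Y_2$. The conservation of Wronskians gives
$$Y^TY'=Y'^TY,\qquad Y^*Y'-Y'^*Y=2i\kappa\,\Id .$$
Thus $Y$ is invertible, $H=Y'Y^{-1}$ is symmetric, and ${\rm Im}\,H=\kappa(YY^*)^{-1}$. Since $H'+H^2+K=0$, the function
$$w_0(\tau,z)=(\det Y)^{-1/2}e^{\frac i2Hz\cdot z}$$
solves \eqref{eq:schro}. A real Jacobi field $J$ acts on the solutions of \eqref{eq:schro} by the unitary operators
$$\pi_Jw(\tau,z)=e^{i(J'\cdot z-\frac12J\cdot J')}\,w(\tau,z-J).$$
We take for $J$ the first column of $Y_2$. For $k\in\R$, a direct computation gives
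\begin{equation}\label{eq:ratio}
\pi_{kJ}w_0=e^{ik\zeta_\kappa\cdot z-ik^2\phi_\kappa}\,w_0,\qquad
\zeta_\kappa=J'-HJ=(Y^T)^{-1}e_1,\qquad\phi_\kappa=\tfrac12\,\zeta_\kappa\cdot J,
\end{equation}
where $e_1$ is the first basis vector. We have $\zeta_\kappa'=-H\zeta_\kappa$, and so $\phi_\kappa'=\frac12\zeta_\kappa\cdot\zeta_\kappa$.

The zeros of $\det Y_1$ are focal points, so they are isolated. Away from them, the formulae for $\zeta_\kappa$ and $\phi_\kappa$ make sense for $\kappa=0$. They define real functions $\zeta$ and $\phi$, and
\begin{equation}\label{eq:phi}
\phi'=\tfrac12|\zeta|^2>0 .
\end{equation}

We use the $\C^2$-valued solution of \eqref{eq:schro} given by
\begin{equation}\label{eq:w}
w=c_{k,\kappa}\left(w_0,\ \pi_{kJ}w_0+\tfrac12\,\pi_{-kJ}w_0\right),
\end{equation}
where $c_{k,\kappa}>0$ normalizes its $L^2$ norm. For real $\varphi$ and $\vartheta$, let $\Pi(\varphi,\vartheta)$ be the orthogonal projector of $\C^2$ onto the line spanned by
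$$\left(1,\ e^{-i\varphi}\left(e^{i\vartheta}+\tfrac12e^{-i\vartheta}\right)\right).$$
The first of the next two lemmas says that these projectors describe the polarization of $w$. The second one says that no fixed vector can stay in their range as $\varphi$ varies, whatever $\vartheta$ does.

\begin{lemma}\label{lem:dark}
Fix $k$ and a compact set $\mathcal I$ on which $\det Y_1\neq0$. As $\kappa\to0$, uniformly for $\tau\in\mathcal I$,
$$
\int_{|z|\leq\kappa^{-2/3}}\left|\left(\Id-\Pi(k^2\phi,k\zeta\cdot z)\right)w\right|^2dz+\int_{|z|>\kappa^{-2/3}}|w|^2\,dz\longrightarrow0 .
$$
\end{lemma}

\begin{proof}
On $\mathcal I$, we have $\zeta_\kappa=\zeta+O(\kappa)$ and $\phi_\kappa=\phi+O(\kappa)$. By \eqref{eq:ratio}, the first integrand is $O(\kappa^{2/3})|w|^2$. The functions $|w_0|$ and $|\pi_{\pm kJ}w_0|$ are Gaussians of the same norm, of width $O(\kappa^{-1/2})$, with bounded centres. Since $c_{k,\kappa}\|w_0\|_{L^2}\leq1$, the second integral tends to $0$ as well.
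\end{proof}

\begin{lemma}\label{lem:ellipse}
For a unit vector $e\in\C^2$, set $\mu(\varphi,e)=\min_\vartheta|(\Id-\Pi(\varphi,\vartheta))e|^2$. Then
$$c_0:=\min_{|e|=1}\frac1{2\pi}\int_0^{2\pi}\mu(\varphi,e)\,d\varphi\ \in(0,1].$$
\end{lemma}

\begin{proof}
The function $\mu$ is continuous, with values in $[0,1]$. If $\mu(\varphi,e)=0$, then $e$ is proportional to some $(1,r)$, and $e^{i\varphi}r$ lies on the ellipse $\{\frac32\cos\vartheta+\frac i2\sin\vartheta\}$. A circle meets this ellipse in at most four points. So, for each $e$, the function $\mu(\cdot,e)$ has at most four zeros in a period, and its mean is positive. We conclude by compactness.
\end{proof}

\subsection{Modification of a damping along a geodesic}

For a continuous damping $a$ of size $2$, we set
$$
\mathfrak c(a)=\min_{\rho\in S^*M,\ |e|=1}\ \frac1T\int_0^T\left(a(\gamma_\rho(t))e,e\right)dt .
$$
We call $a$ \emph{admissible} if it is smooth, $0\leq a\leq\Id$ and $\mathfrak c(a)>c_0/4$.

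\begin{proposition}\label{prop:step}
Let $a$ be admissible, let $L\geq1$ and $\eta>0$, and let $\mathcal P$ be a finite set of pairs $(s,p)$ with $sp<d-1$. There exist an admissible damping $a'$ and $u\in C^\infty([0,L]\times M;\C^2)$ such that
\begin{gather}
|\{a'\neq a\}|\leq\eta,\qquad\max_{(s,p)\in\mathcal P}\|a'-a\|_{W^{s,p}}\leq\eta,\label{eq:small}\\
\max_{t\in[0,L]}|E(u,t)-1|\leq\eta,\qquad\int_0^L\|(\partial_t^2-\Delta+a'\partial_t)u\|_{L^2}\,dt\leq\eta.\label{eq:undamped}
\end{gather}
\end{proposition}

\begin{proof}
Let $\gamma$ be given by Lemma~\ref{lem:geod}. We choose successively a cut-off $\beta$ and parameters $k$, $\kappa$, $\delta$ and $\lambda$.

\medskip

\noindent$\bullet$ \emph{Choice of $\beta$, $k$ and $\kappa$.}
In case (i), let $\mathcal I\subset[-1,L+1]$ be a finite union of compact intervals. In case (ii), let $\mathcal I\subset\R$ be a $\tau_0$-periodic union of compact intervals, finitely many in each period. In both cases, we require that $\mathcal I$ avoid the zeros of $\det Y_1$ and the parameters of the self-intersections of Lemma~\ref{lem:geod}. Let $\beta:\R\to[0,1]$ be smooth, supported in the interior of $\mathcal I$, and periodic in case (ii). Since only isolated points have to be avoided, we can arrange that
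\begin{equation}\label{eq:beta}
{\rm meas}\,\{\tau\in[-1,L+1]:\ \beta(\tau)\neq1\}\leq\frac{\eta^2}{8L}.
\end{equation}

Set $\mu_k(\tau,e)=\mu(k^2\phi(\tau),e)$ for $\tau\in\mathcal I$, and $\mu_k(\tau,e)=1$ otherwise. By \eqref{eq:phi}, we may use $\phi$ as a variable on each component of $\mathcal I$. As $k\to\infty$, the integral of $\mu_k(\cdot,e)$ over a subinterval of $\mathcal I$ therefore tends to the length of this interval times the mean of $\mu(\cdot,e)$. The convergence is uniform in the interval and in $e$. By Lemma~\ref{lem:ellipse}, we can fix $k$ such that
\begin{equation}\label{eq:k}
\frac1T\int_{\tau_1}^{\tau_1+T}\mu_k(\tau,e)\,d\tau\geq\frac{c_0}2\qquad\mbox{for all }\tau_1\in\R\mbox{ and }|e|=1.
\end{equation}
We then fix $\kappa$ so that the quantity in Lemma~\ref{lem:dark} is at most $\eta^2/(8L(L+2))$ on $\mathcal I\cap[-1,L+1]$.

\medskip

\noindent$\bullet$ \emph{Definition of $a'$.}
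Let $\chi_\delta:M\to[0,1]$ be smooth, equal to $1$ in the $\delta$-neighbourhood of $\gamma([-2,L+2])$ and supported in its $3\delta$-neighbourhood, with derivatives of order $j$ bounded by $C_j\delta^{-j}$. We first increase the damping, by setting
$$\tilde a=a+\chi_\delta(\Id-a).$$
The geodesic $\gamma$ embeds $\mathcal I$ in $M$ (modulo $\tau_0$ in case (ii)), so Fermi coordinates are well defined near $\gamma(\mathcal I)$. With $\chi$ as in \eqref{eq:moll}, we set for large $\lambda$
$$
b_\lambda(\tau,y)=\beta(\tau)\,\chi\left(\tfrac12\kappa^{2/3}\sqrt\lambda\,|y|\right)\,\Pi\left(k^2\phi(\tau),\,k\sqrt\lambda\,\zeta(\tau)\cdot y\right),
\qquad a'=\tilde a-b_\lambda .
$$
In case (ii), the Jacobi fields are periodic. Hence so are the function $\phi$ and the normal vector field $\zeta$, and this formula gives the same matrix at every passage of $\gamma$. For large $\lambda$, we have $\tilde a=\Id$ on the support of $b_\lambda$. So $a'$ is smooth and $0\leq a'\leq\Id$.

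Consider a function supported in a set of volume $O(r^{d-1})$, with derivatives of order $j$ of size $O(r^{-j})$. Its norm in $W^{s,p}$ is $O(r^{\frac{d-1}p-s})$. This is clear for integer $s$, and it follows by interpolation for other $s$. We apply it to $\tilde a-a$ with $r=\delta$, and to $b_\lambda$ with $r=\lambda^{-1/2}$. Since $sp<d-1$, we can fix $\delta$ so that \eqref{eq:small} holds for all large $\lambda$.

\medskip

\noindent$\bullet$ \emph{The damping $a'$ is admissible.}
It suffices to prove that
\begin{equation}\label{eq:liminf}
\liminf_{\lambda\to\infty}\mathfrak c(a')\geq\min\left(\mathfrak c(a),\,c_0/2\right).
\end{equation}
Take $\lambda_j\to\infty$, with corresponding dampings $a'_j$, and take geodesics $\gamma_j:[0,T]\to M$ and unit vectors $e_j$. After extraction, $\gamma_j$ converges to a geodesic $\tilde\gamma$ and $e_j$ converges to $e$. Set
$$F_j(t)=\left(a'_j(\gamma_j(t))e_j,e_j\right),\qquad\Theta=\{t\in[0,T]:\ \tilde\gamma(t)\in\gamma(\mathcal I)\}.$$
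If $t\notin\Theta$, then $b_{\lambda_j}(\gamma_j(t))=0$ for large $j$.

Assume first that $\Theta$ has measure zero. Since $\tilde a\geq a$, Fatou's lemma gives
$$\liminf_j\frac1T\int_0^TF_j\,dt\geq\mathfrak c(a).$$

Otherwise $\Theta$ has an accumulation point, at which $\tilde\gamma$ and $\gamma$ are tangent. Then $\tilde\gamma(t)=\gamma(\tau_1\pm t)$, and one of these parameters belongs to $\mathcal I$. In case (i), they all belong to $[-2,L+2]$, because $T\leq1$. In both cases, $\tilde a=\Id$ along $\gamma_j$ for large $j$.

If $\tau_1\pm t\notin\mathcal I$, then $t\notin\Theta$, because $\mathcal I$ avoids the self-intersections. In that case $F_j(t)=1$ for large $j$. If $\tau_1\pm t\in\mathcal I$, we use that, on the support of $b_\lambda$,
$$\left((\Id-b_\lambda(\tau,y))e_j,e_j\right)\geq\mu(k^2\phi(\tau),e_j),$$
where the right-hand side depends neither on $y$ nor on $\lambda$. In either situation,
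$$\liminf_jF_j(t)\geq\mu_k(\tau_1\pm t,e).$$
Fatou's lemma and \eqref{eq:k} now give $\liminf_j\frac1T\int_0^TF_j\,dt\geq c_0/2$. This proves \eqref{eq:liminf}.

\medskip

\noindent$\bullet$ \emph{The beam is almost undamped.}
Let $u=u_\lambda$ be given by \eqref{eq:beam} and \eqref{eq:w}, and write $z=\sqrt\lambda\,y$. Where $\beta(\tau)=1$ and $|z|\leq\kappa^{-2/3}$, we have
$$a'=\Id-\Pi(k^2\phi,k\zeta\cdot z).$$
Elsewhere we use $0\leq a'\leq\Id$. For $t\in[0,L]$, only the parameters $\tau\in[-1,L+1]$ occur, and $\int_0^L|\alpha(\tau-t)|^2dt\leq1$. By \eqref{eq:residual}, \eqref{eq:beta} and the choice of $\kappa$,
$$
\limsup_{\lambda\to\infty}\int_0^L\|a'\partial_tu_\lambda\|_{L^2}^2\,dt\leq\frac{\eta^2}{8L}+(L+2)\,\frac{\eta^2}{8L(L+2)}=\frac{\eta^2}{4L}.
$$
The Cauchy--Schwarz inequality and \eqref{eq:residual} give \eqref{eq:undamped} for large $\lambda$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:negative}}

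Enumerate the rational pairs $(s,p)$ with $s>0$, $p\geq1$ and $sp<d-1$, and let $\mathcal P_n$ consist of the first $n$ of them. Start from the admissible damping $a^{(0)}=\Id$. We obtain $a^{(n)}$ and $u_n$ by applying Proposition~\ref{prop:step} to $a^{(n-1)}$, with $L=n$, $\mathcal P=\mathcal P_n$ and $\eta=\eta_n\leq2^{-n-1}\min(1,|M|)$. The functions $u_j$ with $j<n$ are smooth, so by \eqref{eq:small} we can take $\eta_n$ so small that
\begin{equation}\label{eq:old}
\int_0^j\|(a^{(n)}-a^{(n-1)})\,\partial_tu_j\|_{L^2}\,dt\leq2^{-n}\qquad\mbox{for }j<n.
\end{equation}

By \eqref{eq:small}, the sequence $a^{(n)}$ converges almost everywhere to a damping $a$ with $0\leq a\leq\Id$. It also converges in $W^{s,p}$ for each pair of our list. Since $W^{s',p'}\subset W^{s,p}$ for $s'>s$ and $p'\geq p$, this proves (1).

By Lemma~\ref{lem:tubes}(2), the $a^{(n)}$ satisfy (GGCC) with constants independent of $n$. Passing to the limit in each tube, we see that $a$ satisfies it too. Moreover $a=\Id$ on a set of measure at least $|M|/2$, which gives (UC). This proves (2).

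Finally, \eqref{eq:undamped} and \eqref{eq:old} give
$$\int_0^j\|(\partial_t^2-\Delta+a\partial_t)u_j\|_{L^2}\,dt\leq2^{1-j}.$$
Set $Z_j(t)=(u_j(t),\partial_tu_j(t))\in\mathcal H$. Since $S(t)$ is a contraction, Duhamel's formula yields
$$\|Z_j(j)-S(j)Z_j(0)\|_{\mathcal H}\leq2^{1-j}.$$
The norms of $Z_j(0)$ and $Z_j(j)$ both tend to $\sqrt2$, so $\|S(j)\|\to1$. The function $t\mapsto\|S(t)\|$ is non-increasing and bounded by $1$, which proves (3).\qed

\section{Appendix A: the spectral criterion}

This appendix contains the proof of Proposition~\ref{prop:window}. The generator of $S(t)$ is $\mathcal A-\mathcal D$, where
$$\mathcal A(u,v)=(v,\Delta u),\qquad\mathcal D(u,v)=(0,av).$$
The operator $\mathcal A$ is skew-adjoint on $\mathcal H$ and has compact resolvent. By the Gearhart--Pr\"uss theorem~\cite{Pruss}, a contraction semigroup on a Hilbert space is exponentially stable if the resolvent of its generator exists and is uniformly bounded on $i\R$. Since this resolvent is compact here, it is enough to prove $\|Z\|\leq C\|F\|$ whenever $F=(\mathcal A-\mathcal D-i\lambda)Z$ and $\lambda\in\R$.

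We may assume that $\eps$ is smaller than the first positive eigenvalue of $\sqrt{-\Delta}$. Write $Z=(u,v)$. Taking the real part of $(F,Z)$ gives
$$\|a^{1/2}v\|^2\leq\|F\|\,\|Z\|.$$
Split $Z=Z_0+Z_1$, where $Z_0=(u_0,v_0)$ is the spectral component of $Z$ for $-i\mathcal A$ in the interval $[\lambda-\eps/2,\lambda+\eps/2]$. Then
$$\|Z_1\|\leq\tfrac2\eps\|(\mathcal A-i\lambda)Z\|\leq C\left(\|F\|+\|a^{1/2}v\|\right).$$
The eigenvalues in this interval are all positive, all negative, or all zero. Hence $v_0$ belongs to some $\mathcal E_{\lambda',\eps}$, and $\|Z_0\|^2\leq2\|v_0\|^2$. By \eqref{eq:window},
$$\|Z_0\|\leq C\|a^{1/2}v_0\|\leq C'\left(\|a^{1/2}v\|+\|Z_1\|\right).$$
Altogether $\|Z\|^2\leq C(\|F\|^2+\|F\|\,\|Z\|)$, which gives the required bound.

\section{Appendix B: Lipschitz functions of commuting operators}

This appendix contains the proof of Lemma~\ref{lem:lip}. We may assume $\eta,\Lambda>0$. Differentiating along the segment $[0,\xi]$, we obtain
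$$\|e^{-i\xi\cdot B}We^{i\xi\cdot A}-W\|\leq\sqrt N\,\eta\,|\xi|,\qquad\xi\in\R^N.$$
Let $\varrho$ be a Schwartz function of integral $1$ whose Fourier transform is supported in the unit ball. For $r>0$, set
$$W_r=\int_{\R^N}\varrho(\xi)\,e^{-i\xi\cdot B/r}\,W\,e^{i\xi\cdot A/r}\,d\xi .$$
Then $\|W_r\|\leq C$ and $\|W_r-W\|\leq C\eta/r$.

For $f_1,f_2\in C_c^\infty(\R^N)$, Fourier inversion gives
$$
f_2(B)W_rf_1(A)=(2\pi)^{-2N}\iint\widehat\Psi(\xi,\xi')\,e^{i\xi'\cdot B}\,W\,e^{i\xi\cdot A}\,d\xi\,d\xi',
$$
where $\Psi(x,y)=f_1(x)f_2(y)\,\widehat\varrho((y-x)/r)$. This operator vanishes when the supports of $f_1$ and $f_2$ are more than $r$ apart. Partition $\R^N$ into the cubes $Q_\nu=r\nu+[0,r)^N$, $\nu\in\mathbb Z^N$. It follows that
$${\bf 1}_{Q_{\nu+\nu'}}(B)\,W_r\,{\bf 1}_{Q_\nu}(A)=0\qquad\mbox{for }|\nu'|>C_N.$$

Let $f_r$ be equal to $f(r\nu)$ on $Q_\nu$, so that $\|f-f_r\|_\infty\leq Cr\Lambda$. We have
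$$
W_rf_r(A)-f_r(B)W_r=\sum_{|\nu'|\leq C_N}\ \sum_\nu\left(f(r\nu)-f(r\nu+r\nu')\right){\bf 1}_{Q_{\nu+\nu'}}(B)\,W_r\,{\bf 1}_{Q_\nu}(A).
$$
For fixed $\nu'$, the terms of the inner sum act between mutually orthogonal subspaces, so this sum has norm at most $Cr\Lambda$. Therefore
$$\|Wf(A)-f(B)W\|\leq C\left(\frac\eta r+r\Lambda\right),$$
and the choice $r=\sqrt{\eta/\Lambda}$ proves the lemma.

\end{document}
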